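\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,enumitem,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\La}{\Lambda}
\newcommand{\va}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Bad}{Bad}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Gibbs States of the XY Model]{Gibbs States of the XY Model with Arbitrary Boundary Conditions:\\ Uniform Estimates and Absence of Interfaces}
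\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the classical XY model on $\Z^d$ at any temperature where the pressure is differentiable. We prove that, uniformly over all boundary conditions on a cube of side of order $L$, only $o(L^{d-1})$ sites in the inner half of the cube have a local law that differs by a given amount from every mixture of the rotated plus states. Hence no Gibbs state contains a rigid interface, of any shape or orientation. In particular, every Gibbs state that is periodic in $d-1$ directions is translation invariant. This extends the theorem of Fr\"ohlich and Pfister on the absence of interfaces from Dobrushin boundary conditions to all Gibbs states. The proof rests on a Dirichlet--Neumann bracketing for the excess free energy of a boundary condition.
\end{abstract}

\subjclass[2020]{82B20, 82B24, 60K35}
\keywords{XY model, Gibbs state, Dobrushin state, rigid interface, correlation inequality, uniform estimate}

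\maketitle

\section{Introduction}

\subsection{Background and problem setting}

Let $d\geq2$, $\beta>0$, and $\T:=\R/2\pi\Z$. A configuration of the XY model assigns an angle $\theta_x\in\T$ to each site $x\in\Z^d$. For a nearest-neighbor edge $e=xy$ we write $c_e(\theta):=\cos(\theta_x-\theta_y)$. Let $\La_L:=\{-L,\dots,L\}^d$ and $\pa\La_L:=\La_L\setminus\La_{L-1}$. A boundary condition $\xi\in\T^{\pa\La_L}$ determines the probability measure
\[
\mu_{L,\xi}(\mathrm d\theta)\propto\exp\Big(\beta\sum_{e\subset\La_L}c_e(\theta)\Big)\prod_{x\in\La_{L-1}}\mathrm d\theta_x,
\qquad\theta|_{\pa\La_L}=\xi .
\]
We denote by $\cG_L$ the set of all mixtures of the measures $\mu_{L,\xi}$. A Gibbs state is a probability measure on $\T^{\Z^d}$ whose restriction to $\La_L$ belongs to $\cG_L$ for every $L$.

The measures $\mu_{L,0}$ converge to a translation-invariant Gibbs state $\mu^0$, the plus state. Adding a constant $\alpha$ to all angles gives a state $\mu^\alpha$, and we set
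\[
\cM:=\Big\{\int_\T\mu^\alpha\,\lambda(\mathrm d\alpha):\lambda\text{ is a probability measure on }\T\Big\}.
\]
For $d\geq3$ and large $\beta$, the states $\mu^\alpha$ are pairwise distinct, by the theorem of Fr\"ohlich, Simon, and Spencer \cite{FSS76}. One then asks whether two of these phases can coexist across an interface.

For the Ising model they can. Dobrushin \cite{Dob72} showed that, for $d\geq3$ and low temperature, opposite boundary values on two half-spaces produce a Gibbs state with a rigid interface. This state is invariant under $d-1$ independent translations, but not under all translations. See also van Beijeren \cite{vB75}, and Jiang and Lang \cite{JL26} for $d\geq4$.

For the XY model, the translation-invariant states were studied by Bricmont, Fontaine, and Landau \cite{BFL77}, by Messager, Miracle-Sol\'e, and Pfister \cite{MMP78}, and by Pfister \cite{Pfi82}. Fr\"ohlich and Pfister \cite{FP83} proved that, when the pressure is differentiable at $\beta$, every Gibbs state that is periodic in all $d$ directions belongs to $\cM$. They also proved that the surface tension vanishes, and deduced that Dobrushin's boundary conditions do not create an interface. Finally, they proposed that vortex sheets, which have codimension two, may break translation invariance for $d\geq4$. Shlosman and Vignaud \cite{SV07} conjectured that rigid interfaces do occur for some other rotation-invariant interactions, at a first-order transition, and proved rigidity in a discrete version of such a model.

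These results leave open whether some other boundary condition can produce an interface in the XY model. The free energy cost of Dobrushin's boundary condition is $o(L^{d-1})$. The cost of a general boundary condition is of order $L^{d-1}$, which is also the cost of the interface that one wants to exclude. Estimates that hold for all boundary conditions were recently obtained by Garban and de Montgolfier \cite{GM26}. They proved that energy minimizers have interior energy $O(L^{d-2}\log^2L)$, so that minimizers contain no walls. They extended this bound to $\mu_{L,\xi}$ when $\beta$ is large depending on $L$. That regime does not include the limit $L\to\infty$ at a fixed temperature.

We answer the question at fixed temperature. Let $\kappa(\beta):=\mu^0(c_e)$, which does not depend on the edge $e$. Throughout the paper we make the following assumption.
\begin{enumerate}[label=$(\mathrm H)$]
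\item\label{H} The function $\kappa$ is left-continuous at $\beta$.
\end{enumerate}
Since $\kappa$ is non-decreasing, \ref{H} holds for all but countably many $\beta$. Since $d\,\kappa(\beta)$ is a subgradient of the pressure, it holds whenever the pressure is differentiable at $\beta$.

We locate the defects of a state by comparing its local laws with those of $\cM$. Let $(T_x\theta)_y:=\theta_{x+y}$.

\begin{defn}[Bad set]
Let $f$ be a real continuous function of finitely many spins, and let $\eta>0$. The bad set of a measure $\mu$ is
\[
\Bad(\mu;f,\eta):=\Big\{x:\ \mu(f\circ T_x)>\max_{\alpha\in\T}\mu^\alpha(f)+\eta\Big\},
\]
where $x$ ranges over the sites for which $\mu(f\circ T_x)$ is defined.
\end{defn}

Our main result says that the bad set is always smaller than a hypersurface.

\begin{mainthm}\label{thmuniform}
For every $f$ and $\eta$ as above,
\[
\lim_{L\to\infty}\ \sup_{\mu\in\cG_{2L}}\ \frac{\#\big(\Bad(\mu;f,\eta)\cap\La_L\big)}{L^{d-1}}=0 .
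\]
\end{mainthm}

The supremum includes every boundary condition and every Gibbs state. This rules out interface states in each of the two usual senses.

\begin{mainthm}\label{thminterface}
Let $\mu$ be a Gibbs state.
\begin{enumerate}[label=$(\arabic*)$]
\item If $\mu$ is invariant under $d-1$ linearly independent translations of $\Z^d$, then $\mu\in\cM$. In particular, $\mu$ is translation invariant.
\item Let $n\in\R^d$ be a unit vector, and let $f$ be as above. If $\mu(f\circ T_x)\to s_\pm$ as $x\cdot n\to\pm\infty$, uniformly in $x$, then $s_+=s_-$. In particular, $\mu$ cannot converge to two different phases on the two sides of a hyperplane.
\end{enumerate}
\end{mainthm}

\begin{rem}
Some comments on the scope of these results are in order.
\begin{enumerate}
\item No low-temperature assumption is made. For the Ising model in $d\geq3$, the analogues of both theorems fail, as Dobrushin's state shows.
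\item Theorem \ref{thmuniform} gives no rate, and it does not exclude defects of codimension two. Thus we do not decide whether all Gibbs states in $d=3$ are translation invariant. We show that an interface cannot be the cause of a failure.
\item We do not treat the values of $\beta$, if there are any, at which \ref{H} fails.
\end{enumerate}
\end{rem}

The proof of Theorem \ref{thmuniform} starts from a bound in terms of the ground state energy
\[
\cE_L(\xi):=\min\Big\{\sum_{e\subset\La_L}\big(1-c_e(\zeta)\big):\ \zeta\in\T^{\La_L},\ \zeta|_{\pa\La_L}=\xi\Big\}.
\]

\begin{mainthm}\label{thmenergy}
There are $\rho$ and $K$, depending only on $d,\beta,f$, and $\eta$, with the following property. If $L>\rho$ and $\mu=\int\mu_{L,\xi}\,\lambda(\mathrm d\xi)$, then
\[
\#\big(\Bad(\mu;f,\eta)\cap\La_{L-\rho}\big)\leq K\int\cE_L(\xi)\,\lambda(\mathrm d\xi).
\]
\end{mainthm}

\begin{rem}
Theorem \ref{thmenergy} is a finite-volume form of the principle that a small surface tension excludes an interface \cite{BLP80,FP83}. For a general boundary condition it gives only $O(L^{d-1})$. The main work in this paper is the passage from $O(L^{d-1})$ to $o(L^{d-1})$.
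\end{rem}

That passage follows a scheme from the regularity theory of minimizing harmonic maps \cite{HKL88,Luc88}: select a good surface by averaging, modify the map in a thin layer, and fill the interior cheaply. The role of the energy is played by the excess free energy $F$ of a boundary condition. It decreases when edges are removed, and it increases when spins are pinned, whatever their values. So $F$ lies between a sum of Neumann cell problems and a sum of Dirichlet cell problems. We show that the two sums almost agree when the data look locally like a sample of some $\mu^\alpha$, and Theorem \ref{thmenergy} provides a surface on which this is the case. The values pinned in different cells need not agree. They are joined by a slow rotation, which is where the continuous symmetry is essential.

\subsection{Organization of this paper}

Section \ref{secpre} contains the correlation inequalities and the properties of $F$. Section \ref{seccoupling} couples the plus state with its finite-volume approximations. Section \ref{seccell} treats the cell problems and the bracketing inequality. Theorem \ref{thmenergy} is proved in Section \ref{secenergy}, and Theorems \ref{thmuniform} and \ref{thminterface} in Section \ref{secproof}.

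\subsection{Notations and conventions}

\begin{itemize}
\item The letter $C$ stands for positive constants that depend only on $d$ and $\beta$.
\item Integrals and densities on $\T^V$ refer to the Haar probability measure.
\item For a finitely supported integer-valued $m$, we write $\widehat\mu(m):=\mu(e^{im\cdot\theta})$. We call $m$ neutral if $\sum_xm_x=0$.
\item A box is a product of finite integer intervals. For a box $D\subset\Z^d$, we denote by $\nu_D$ the XY measure with $\theta=0$ outside $D$. Thus $\mu_{L,0}$ is the restriction of $\nu_{\La_{L-1}}$ to $\La_L$.
\item We use the Markov property in the following form. If $\mu\in\cG_L$ and $x+\La_r\subset\La_L$, then the law of $(T_x\theta)|_{\La_r}$ under $\mu$ belongs to $\cG_r$.
\end{itemize}

\section{Preliminaries}\label{secpre}

\subsection{Correlation inequalities}

Let $(V,E)$ be a finite graph with couplings $J\in[0,\infty)^E$. A pinning is a map $\xi:P\to\T$, where $P\subset V$, and $0_P$ denotes the zero pinning on $P$. Define
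\[
Z(J,\xi):=\int\exp\Big(\sum_{e\in E}J_ec_e(\theta)\Big)\prod_{x\in V\setminus P}\mathrm d\theta_x,\qquad\theta|_P=\xi,
\]
and let $\langle\cdot\rangle_{J,\xi}$ be the corresponding expectation. The sum includes the edges between pinned vertices.

\begin{lem}[Ginibre \cite{Gin70}]\label{lemginibre}
For every $m\in\Z^V$, the number $\langle e^{im\cdot\theta}\rangle_{J,0_P}$ is non-negative, and it is non-decreasing in $J$ and in $P$.
\end{lem}

It follows that $\nu_D\to\mu^0$ as $D\uparrow\Z^d$. Hence $\mu^0$ is invariant under all automorphisms of $\Z^d$ and under $\theta\mapsto-\theta$. It also follows that $\kappa$ is non-decreasing.

The next lemma is a matrix form of the inequalities of \cite{MMP78}. Its proof is Ginibre's duplication of variables.

\begin{lem}\label{lempositive}
Let $\nu:=\langle\cdot\rangle_{J,\xi}$ and $\nu_0:=\langle\cdot\rangle_{J,0_P}$. If $k_1,\dots,k_N\in\Z^V$ are congruent modulo $2\Z^V$, then the matrix with entries
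\begin{equation}\label{kernel}
H(k_p,k_q):=\widehat\nu\Big(\frac{k_p-k_q}2\Big)\,\widehat\nu_0\Big(\frac{k_p+k_q}2\Big)
\end{equation}
is positive semidefinite. In particular,
\begin{equation}\label{MMP}
|\widehat\nu(m)|\leq\widehat\nu_0(m)\quad\text{for every }m\in\Z^V.
\end{equation}
\end{lem}

\begin{proof}
Let $(\theta,\theta')$ have law $\nu\otimes\nu_0$, and substitute $\theta=\varphi+\psi$, $\theta'=\varphi-\psi$. At a free vertex this is a surjective homomorphism of $\T^2$, so it preserves Haar measure. At $x\in P$ we fix $\varphi_x=\psi_x$ with $2\varphi_x=\xi_x$. We have
\[
c_e(\theta)+c_e(\theta')=2c_e(\varphi)c_e(\psi),\qquad
\frac{k-l}2\cdot\theta+\frac{k+l}2\cdot\theta'=k\cdot\varphi-l\cdot\psi .
\]
Given complex numbers $z_p$, put $u(\varphi):=\sum_pz_pe^{ik_p\cdot\varphi}$. Expanding the exponential gives
\[
Z(J,\xi)Z(J,0_P)\sum_{p,q}z_p\overline{z_q}H(k_p,k_q)
=\sum_{n\in\Z_{\geq0}^E}\prod_e\frac{(2J_e)^{n_e}}{n_e!}\,
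\Big|\int u(\varphi)\prod_ec_e(\varphi)^{n_e}\ud\varphi\Big|^2\geq0 .
\]
The choice $k_1=m$, $k_2=-m$ yields \eqref{MMP}.
\end{proof}

The matrix \eqref{kernel} is linear in $\nu$. We may therefore average over $\xi\in\T^{\pa\La_L}$ and let $L\to\infty$. Thus Lemma \ref{lempositive} also holds with $\nu$ any Gibbs state and $\nu_0=\mu^0$.

By \eqref{MMP}, the state $\mu^0$ maximizes the real part of every Fourier coefficient among Gibbs states, so it is extremal. Extremal states are tail trivial, and hence mixing \cite[Chapter 7]{Geo11}. Since $\mu^0(\sin\theta_x)=0$, we obtain
\begin{equation}\label{mixing}
\mu^0(\sin\theta_x\sin\theta_y)\to0\quad\text{as }|x-y|\to\infty .
\end{equation}

\subsection{Weak edges}

The following characterization of $\cM$ is essentially due to \cite{MMP78,Pfi82}. We include the proof to show that it needs no invariance assumption.

\begin{lem}\label{lemrigid}
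If $\mu$ is a Gibbs state with $\mu(c_e)\geq\kappa(\beta)$ for every edge $e$, then $\mu\in\cM$.
\end{lem}

\begin{proof}
First, $\widehat\mu{}^0(n)>0$ for every neutral $n$. Indeed, by Lemma \ref{lemginibre} we may set all couplings to zero outside a finite tree that contains the support of $n$. The increments of $\theta$ along the edges of the tree are then independent, and all Fourier coefficients of $e^{\beta\cos}$ are positive.

Let $m=\delta_x-\delta_y$ for an edge $xy$, and let $n$ be neutral. By the hypothesis and \eqref{MMP}, $\widehat\mu(m)=\widehat\mu{}^0(m)$. Consider \eqref{kernel} for the three vectors $m$, $-m$, $m+2n$. Its quadratic form vanishes on $(1,-1,0)$, so this vector lies in the kernel of the matrix. Thus $H(m+2n,m)=H(m+2n,-m)$, that is,
\[
\widehat\mu(n)\,\widehat\mu{}^0(m+n)=\widehat\mu(m+n)\,\widehat\mu{}^0(n).
\]
By induction from $n=0$, we get $\widehat\mu(n)=\widehat\mu{}^0(n)$ for all neutral $n$. Hence the average of $\mu$ over all global rotations is $\int_\T\mu^\alpha\ud\alpha$.

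Every Gibbs state is the barycenter of a unique probability measure on the extremal states \cite[Theorem 7.26]{Geo11}. Let $w$ be this measure for $\mu$. By uniqueness, the rotation average of $w$ is carried by $\{\mu^\alpha:\alpha\in\T\}$. This set is rotation invariant, so it carries $w$ as well.
\end{proof}

For $\delta>0$, define the set of weak edges of $\mu$ by
\[
W(\mu;\delta):=\{e:\ \mu(c_e)<\kappa(\beta)-\delta\}.
\]
Every bad site is close to a weak edge.

\begin{lem}\label{lemlocal}
Given $f$ and $\eta$, there are $\rho\geq1$ and $\delta>0$ with the following property. If $\mu\in\cG_L$ and $x\in\Bad(\mu;f,\eta)\cap\La_{L-\rho}$, then $x+\La_\rho$ contains an edge of $W(\mu;\delta)$.
\end{lem}

\begin{proof}
Otherwise, for all large $j$ there is $\mu_j\in\cG_j$ such that $\mu_j(c_e)\geq\kappa(\beta)-1/j$ for all $e\subset\La_j$ and $\mu_j(f)>\max_\alpha\mu^\alpha(f)+\eta$. A subsequence converges locally to a Gibbs state $\mu$, and $\mu\in\cM$ by Lemma \ref{lemrigid}. This contradicts $\mu(f)\geq\max_\alpha\mu^\alpha(f)+\eta$.
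\end{proof}

\subsection{The excess free energy}

\begin{defn}
The excess free energy of a pinning $\xi:P\to\T$ is
\[
F(J,\xi):=\log Z(J,0_P)-\log Z(J,\xi).
\]
\end{defn}

The reference system changes together with $J$ and $P$. This is what makes the following rules exact.

\begin{lem}\label{lemF}
The function $F$ has the following properties.
\begin{enumerate}[label=$(\arabic*)$]
\item\label{F1} $0\leq\pa F/\pa J_e\leq2$ for every edge $e$, and $F\geq0$.
\item\label{F2} If a pinning $\zeta:P'\to\T$ extends $\xi$, then $F(J,\xi)\leq F(J,\zeta)$.
\item\label{F3} Suppose that the edges with $J_e>0$ are split into classes, and that no free vertex is incident to two different classes. Then $F$ is the sum of the excess free energies of the classes. A class that consists of one edge $e$ with both ends pinned contributes $J_e(1-c_e(\xi))$.
\item\label{F4} $F(J,\xi+\alpha)=F(J,\xi)$ for every constant $\alpha\in\T$.
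\end{enumerate}
\end{lem}

\begin{proof}
We have $\pa F/\pa J_e=\langle c_e\rangle_{J,0_P}-\langle c_e\rangle_{J,\xi}$, which lies in $[0,2]$ by \eqref{MMP}. Since $F(0,\xi)=0$, this proves \ref{F1}.

The ratio $Z(J,\zeta)/Z(J,\xi)$ is the density of $\theta|_{P'\setminus P}$ under $\langle\cdot\rangle_{J,\xi}$, evaluated at $\zeta$. This density is smooth, so it is the sum of its Fourier series. By \eqref{MMP},
\[
\frac{Z(J,\zeta)}{Z(J,\xi)}
=\sum_{m\in\Z^{P'\setminus P}}\langle e^{im\cdot\theta}\rangle_{J,\xi}\,e^{-im\cdot\zeta}
\leq\sum_{m\in\Z^{P'\setminus P}}\langle e^{im\cdot\theta}\rangle_{J,0_P}
=\frac{Z(J,0_{P'})}{Z(J,0_P)} .
\]
This is \ref{F2}. Property \ref{F3} holds because both partition functions factorize, and \ref{F4} follows from rotation invariance.
\end{proof}

\section{A coupling for the plus state}\label{seccoupling}

In Section \ref{seccell} we compare $\nu_D$ and $\mu^0$ on functions of a growing number of spins. Weak convergence does not suffice for this, and we need the following stronger statement.

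\begin{prop}\label{propcoupling}
For every $\va>0$ there is an integer $M_0$ with the following property. For every box $D$, there is a coupling of $\theta\sim\nu_D$ and $\theta'\sim\mu^0$ such that
\[
\mathbb E\,|e^{i\theta_x}-e^{i\theta'_x}|\leq\va\quad\text{whenever }x+\La_{M_0}\subset D.
\]
\end{prop}

The proof uses the random-cluster representation of Chayes \cite{Cha98}; see also \cite{DF22}, and \cite{DL26} for its use in the disordered phase. The standard facts on the random-cluster model that we use can be found in \cite[Chapters 1 and 3]{Gri06}.

\subsection{The monotone representation}

Write
\[
e^{i\theta_x}=\sigma^1_xa_x+i\sigma^2_xb_x,\qquad a_x:=|\cos\theta_x|,\qquad b_x:=\sqrt{1-a_x^2},\qquad\sigma^1_x,\sigma^2_x\in\{\pm1\}.
\]
Under $\nu_D$ we have $a=1$, $b=0$, and $\sigma^1=1$ outside $D$. Given $a$, the fields $\sigma^1$ and $\sigma^2$ are independent Ising models in $D$. The first has couplings $\beta a_xa_y$ and plus boundary condition. The second has couplings $\beta b_xb_y$ and free boundary condition.

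Let $\omega^1$ and $\omega^2$ be their FK configurations. Given $a$, these are independent random-cluster configurations with cluster weight $2$ and edge parameters
\[
p^1_{xy}:=1-e^{-2\beta a_xa_y},\qquad p^2_{xy}:=1-e^{-2\beta b_xb_y}.
\]
Edges that do not meet $D$ are declared open in $\omega^1$ and closed in $\omega^2$. To recover the spins, one puts $\sigma^1=1$ on the infinite cluster of $\omega^1$, and gives independent uniform signs to the finite clusters of $\omega^1$ and of $\omega^2$.

Let $\Phi_D$ be the law of $X=(a,\omega^1,\omega^2)$. We order such triples by declaring that $X$ increases when $a$ and $\omega^1$ increase and $\omega^2$ decreases. The symbol $\succeq$ denotes this order and the associated stochastic order.

\begin{lem}\label{lemmonotone}
If $D\subset D'$ are boxes, then $\Phi_D\succeq\Phi_{D'}$.
\end{lem}

\begin{proof}
Under $\Phi_{D'}$, the density of $a|_{D'}$ with respect to a product measure is proportional to $g(a):=Z^1(a)Z^2(b)$, where $Z^1$ and $Z^2$ are the two Ising partition functions. By the two Griffiths inequalities,
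\[
\pa_{a_x}\pa_{a_y}\log Z^1\geq0,\qquad\pa_{b_x}\pa_{b_y}\log Z^2\geq0\qquad\text{for }x\neq y.
\]
Since $b_x$ is a decreasing function of $a_x$, it follows that
\[
g(a\vee a')\,g(a\wedge a')\geq g(a)\,g(a').
\]

Now let $a\in[0,1]^D$, and write $(a,s)$ for its extension by $s\in[0,1]^{D'\setminus D}$. Under $\Phi_D$, the density of $a$ is proportional to $g_1(a):=g(a,1)q(a)$. Here $q(a)$ is the probability that $\sigma^1=1$ on $D'\setminus D$ in the first Ising model in $D'$, with moduli $(a,1)$. By the second Griffiths inequality, $q$ is non-decreasing. Hence, for every $s$, the function $g_2:=g(\cdot,s)$ satisfies
\[
g_1(a\vee a')\,g_2(a\wedge a')\geq g_1(a)\,g_2(a').
\]
By the Holley--Preston theorem \cite{Pre74}, this inequality implies that the law with density proportional to $g_1$ dominates the law with density proportional to $g_2$. Averaging over $s$ shows that $a$ is stochastically larger under $\Phi_D$ than under $\Phi_{D'}$.

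Finally, $p^1$ increases with $a$, and $p^2$ decreases with $a$. Declaring an edge open amounts to raising its parameter to $1$. The random-cluster measure is stochastically increasing in its edge parameters, and the lemma follows.
\end{proof}

Consequently, $\Phi_D$ converges as $D\uparrow\Z^d$ to a translation-invariant measure $\Phi$. For every continuous increasing local function $h$,
\begin{equation}\label{sandwich}
\Phi(h)\leq\Phi_D(h\circ T_x)\leq\Phi_{\La_M}(h)\quad\text{whenever }x+\La_M\subset D.
\end{equation}

\begin{lem}\label{lemfinite}
Under $\Phi$, all clusters of $\omega^2$ are almost surely finite.
\end{lem}

\begin{proof}
Under $\Phi_D$, given $a$ and the states of all other edges, the edge $e$ is open in $\omega^2$ with probability at least $p^2_e/2$. This bound passes to $\Phi$, because $p_e^2$ is a continuous function of $a$. Under $\Phi$, the variable $b_x$ has the law of $|\sin\theta_x|$ under $\mu^0$, so it is almost surely positive. Thus $\omega^2$ is insertion tolerant. A translation-invariant and insertion-tolerant percolation on $\Z^d$ has at most one infinite cluster \cite{BK89,GKN92}.

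Let $\leftrightarrow$ denote connection in $\omega^2$, and put $Y_x:=b_x\one_{\{x\leftrightarrow\infty\}}$. The function $b_xb_y\one_{\{x\leftrightarrow y\}}$ is lower semicontinuous. Therefore
\[
\Phi(Y_xY_y)\leq\Phi\big(b_xb_y\one_{\{x\leftrightarrow y\}}\big)
\leq\lim_{D\uparrow\Z^d}\Phi_D\big(b_xb_y\one_{\{x\leftrightarrow y\}}\big)
=\mu^0(\sin\theta_x\sin\theta_y).
\]
By the Cauchy--Schwarz inequality and \eqref{mixing},
\[
\Phi(Y_0)^2\leq\frac1{(\#\La_L)^2}\sum_{x,y\in\La_L}\Phi(Y_xY_y)\to0\quad\text{as }L\to\infty .
\]
Hence $Y_0=0$ almost surely.
\end{proof}

\subsection{Proof of Proposition \ref{propcoupling}}

Let $A^j_s$ be the event that $0$ is connected to $\pa\La_s$ in $\omega^j$, and let $A^1_\infty:=\bigcap_sA_s^1$. Put $\va':=\va/10$. By Lemma \ref{lemfinite}, we can fix $s$ such that
\[
\Phi(A^1_s)-\Phi(A^1_\infty)\leq\va',\qquad\Phi(A_s^2)\leq\va'.
\]
Let $D\subset D'$. By Lemma \ref{lemmonotone}, we can couple $X\sim\Phi_D$ and $X'\sim\Phi_{D'}$ so that $X\succeq X'$. Choose $M_0>s$ so large that, by \eqref{sandwich}, the following bounds hold whenever $x+\La_{M_0}\subset D$.
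\begin{itemize}
\item $\mathbb E|a_x-a_x'|\leq\va'$ and $\mathbb E|b_x-b_x'|\leq\va'$.
\item The edge configurations of $X$ and $X'$ differ in $x+\La_s$ with probability at most $\va'$.
\item $\mathbb P(T_xX'\in A^1_s\setminus A^1_\infty)\leq\Phi_{\La_{M_0}}(A^1_s)-\Phi(A^1_\infty)\leq2\va'$.
\item $\mathbb P(T_xX'\in A^2_s)\leq\Phi(A_s^2)\leq\va'$, because $A_s^2$ is a decreasing event.
\end{itemize}
The choice of $M_0$ does not depend on $D$ or $D'$.

Attach two independent uniform signs to each site. In both $X$ and $X'$, give every finite cluster of $\omega^j$ the $j$th sign of its lexicographically first site. Outside the three events above, for each $j$ the two $\omega^j$-clusters of $x$ either coincide or are both infinite, so the signs at $x$ agree. Hence
\[
\mathbb E\,|e^{i\theta_x}-e^{i\theta'_x}|\leq2\va'+2(\va'+2\va'+\va')=\va .
\]
Any subsequential limit of these couplings as $D'\uparrow\Z^d$ has the required property.
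\qed

\section{Dirichlet--Neumann bracketing}\label{seccell}

\subsection{The cell problems}

Let $M\geq2$ and $\ell\geq1$ be integers, and let $B:=\{1,\dots,\ell\}^{d-1}$. The cell is the induced subgraph
\[
Q:=B\times\{0,\dots,M\},
\]
with coupling $\beta$ on each edge. Its base is $B\times\{0\}$, and its top is $B\times\{M\}$.

For $\xi\in\T^B$, let $F^N(\xi)$ be the excess free energy of $Q$ with the base pinned to $\xi$ and all other vertices free. Let $F^D(\xi,\alpha)$ be the excess free energy when, in addition, the top is pinned to the constant $\alpha$. Define the gap
\[
\Delta(\xi)=\Delta_{M,\ell}(\xi):=\min_{\alpha\in\T}F^D(\xi,\alpha)-F^N(\xi).
\]
We regard $\Delta$ as a continuous function of the spins on the base. By Lemma \ref{lemF}, it is non-negative and invariant under global rotations.

Let $p_M(\xi)$ be the density of the spins on the top, evaluated at $0$, when only the base is pinned to $\xi$. Put $\pi_M:=\log p_M(0)$. By the definition of $F$,
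\begin{equation}\label{gapdensity}
\Delta(\xi)\leq F^D(\xi,0)-F^N(\xi)=\pi_M-\log p_M(\xi).
\end{equation}
The number $p_M(\xi)$ is a ratio of two partition functions, in which the edges inside the base cancel. Each base vertex lies on exactly one other edge of $Q$. Therefore
\begin{equation}\label{lipschitz}
|\log p_M(\xi)-\log p_M(\xi')|\leq2\beta\sum_{x\in B}|e^{i\xi_x}-e^{i\xi'_x}|.
\end{equation}
We also have
\begin{equation}\label{crude}
0\leq\Delta\leq C\ell^{d-1},\qquad|\pi_M|\leq C\ell^{d-1}.
\end{equation}
The first bound follows from \eqref{gapdensity} and \eqref{lipschitz}. The second holds because at most $d\ell^{d-1}$ edges of $Q$ meet the top.

On average under $\mu^\alpha$, the gap is much smaller than \eqref{crude} suggests.

\begin{prop}\label{propgap}
For every $\va\in(0,1/2)$ there are integers $M\geq1/\va$ and $\ell\geq M/\va$ such that
\[
\mu^\alpha(\Delta_{M,\ell})\leq C\va\ell^{d-1}\quad\text{for every }\alpha\in\T.
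\]
\end{prop}

\begin{proof}
By rotation invariance, it suffices to take $\alpha=0$.

\smallskip
\noindent\textbf{Step 1. Choice of the scales.}
Let $M_0$ be given by Proposition \ref{propcoupling}. Fix integers $M_1>\max\{M_0,1/\va\}$, $N\geq1/\va$, and $\ell\geq2^NM_1/\va$. By \eqref{crude},
\[
\sum_{j=0}^{N-1}\big(\pi_{2^jM_1}-\pi_{2^{j+1}M_1}\big)\leq C\ell^{d-1}.
\]
Hence some $M=2^jM_1$ with $j<N$ satisfies
\begin{equation}\label{pigeonhole}
\pi_M-\pi_{2M}\leq C\va\ell^{d-1}.
\end{equation}

\smallskip
\noindent\textbf{Step 2. An identity in the doubled cell.}
Consider the XY model on the graph $B\times\{-M,\dots,M\}$, and let $\xi$ denote the spins on the middle layer. Let $\gamma'$ be the measure with the lowest layer pinned to $0$. Let $\gamma$ be the measure with both the lowest and the highest layer pinned to $0$.

Under $\gamma'$, the density of the highest layer at $0$ is $p_{2M}(0)$. By the Markov property, its conditional density given $\xi$ is $p_M(\xi)$. So the law of $\xi$ under $\gamma$ has density $p_M(\xi)/p_{2M}(0)$ with respect to its law under $\gamma'$. It follows that
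\[
\gamma(1/p_M)=e^{-\pi_{2M}}.
\]
Let $D:=B\times\{-M+1,\dots,M-1\}$. The measure $\nu_D$ differs from $\gamma$ only by the horizontal edges that leave $D$, and there are at most $CM\ell^{d-2}\leq C\va\ell^{d-1}$ of them. By Jensen's inequality,
\begin{equation}\label{finitevolume}
\nu_D(-\log p_M)\leq\log\nu_D(1/p_M)\leq-\pi_{2M}+C\va\ell^{d-1}.
\end{equation}

\smallskip
\noindent\textbf{Step 3. Passage to the plus state.}
All but $CM_0\ell^{d-2}\leq C\va\ell^{d-1}$ sites $x$ of the middle layer satisfy $x+\La_{M_0}\subset D$. Proposition \ref{propcoupling} and \eqref{lipschitz} therefore give
\[
\mu^0(-\log p_M)\leq\nu_D(-\log p_M)+C\va\ell^{d-1}.
\]
Together with \eqref{gapdensity}, \eqref{pigeonhole}, and \eqref{finitevolume}, this proves the proposition.
\end{proof}

\subsection{Bracketing on a cube}

Let $2\leq M\leq\ell$ and $r\geq10\ell$. We line $\pa\La_r$ with cells as follows. On the face $\{x_d=-r\}$, pack the set
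\[
\{x:x_d=-r,\ |x_i|\leq r-3M\text{ for }i<d\}
\]
with a maximal grid of disjoint copies of $B$. Over each copy, consider the column formed by the sites at heights $0,\dots,2M$ above the face. The sites of the column at heights $0,\dots,M$ form a cell. Do the same on the other faces, and let $\cQ$ be the resulting family of cells.

The columns are pairwise disjoint and meet $\pa\La_r$ only in their bases. The sites at height $2M+1$ over a base belong to no column. Moreover,
\begin{equation}\label{cellcount}
\#\cQ\leq C(r/\ell)^{d-1},
\end{equation}
and at most $C\ell r^{d-2}$ sites of $\pa\La_r$ lie in no base. We call these sites uncovered. For $Q\in\cQ$ and $\xi\in\T^{\pa\La_r}$, we write $F^N_Q(\xi)$, $F_Q^D(\xi,\alpha)$, and $\Delta_Q(\xi)$ for the cell quantities, evaluated on the restriction of $\xi$ to the base of $Q$.

The next proposition bounds the part of $F$ that comes from outside the cells.

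\begin{prop}\label{propbracket}
Let $J$ be couplings on the edges of $\La_r$ such that $0\leq J\leq\beta$, with $J=\beta$ on the edges of every $Q\in\cQ$. Then, for every $\xi\in\T^{\pa\La_r}$,
\[
F(\beta,\xi)-F(J,\xi)\leq\sum_{Q\in\cQ}\Delta_Q(\xi)+C\Big(\frac1M+\frac M\ell+\frac\ell r\Big)r^{d-1}.
\]
\end{prop}

\begin{proof}
\textbf{Step 1. Lower bound.}
Set all couplings outside the cells to zero. By Lemma \ref{lemF}\ref{F1} and \ref{F3},
\begin{equation}\label{lower}
F(J,\xi)\geq\sum_{Q\in\cQ}F^N_Q(\xi).
\end{equation}

\smallskip
\noindent\textbf{Step 2. Extension of the pinning.}
For each $Q$, let $\alpha_Q\in[-\pi,\pi]$ minimize $F^D_Q(\xi,\cdot)$. We extend $\xi$ to a pinning $\zeta$ of all sites of $\La_r$ except those at heights $1,\dots,M-1$ in the cells. In the column of $Q$, put
\[
\zeta:=\Big(2-\frac jM\Big)\alpha_Q\quad\text{at height }j\in\{M,\dots,2M\}.
\]
At the sites of $\La_{r-1}$ that lie in no column, put $\zeta:=0$. By Lemma \ref{lemF}\ref{F2}, $F(\beta,\xi)\leq F(\beta,\zeta)$.

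\smallskip
\noindent\textbf{Step 3. Upper bound.}
Remove every edge that leaves a column in a direction parallel to its base, and every edge with an uncovered endpoint. The number of removed edges is at most
\[
CM\ell^{d-2}\,\#\cQ+C\ell r^{d-2}\leq C\Big(\frac M\ell+\frac\ell r\Big)r^{d-1}.
\]
By Lemma \ref{lemF}\ref{F1}, each removal lowers $F(\beta,\zeta)$ by at most $2\beta$.

Each free vertex is now incident only to edges of its own cell, so Lemma \ref{lemF}\ref{F3} applies. The remaining edges are of three kinds.
\begin{itemize}
\item The edges of a cell $Q$ contribute $F^D_Q(\xi,\alpha_Q)$ in total.
\item The other edges inside a column have both ends pinned. Those parallel to the base contribute nothing. The $M\ell^{d-1}$ perpendicular ones contribute at most $\beta\pi^2/(2M^2)$ each.
\item All other edges have both ends pinned to $0$, and contribute nothing.
\end{itemize}
Using \eqref{cellcount}, we conclude that
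\[
F(\beta,\xi)\leq\sum_{Q\in\cQ}F^D_Q(\xi,\alpha_Q)+C\Big(\frac1M+\frac M\ell+\frac\ell r\Big)r^{d-1}.
\]
Subtracting \eqref{lower} completes the proof.
\end{proof}

\section{The energy estimate: Proof of Theorem \ref{thmenergy}}\label{secenergy}

We show that each weak edge accounts for a fixed amount of excess free energy. This is the only place where \ref{H} is used directly.

\begin{lem}\label{lemcost}
For every $\delta>0$ there is $t\in(0,\beta)$ with the following property. Let $r\geq1$ and $\mu=\int\mu_{r,\xi}\,\lambda(\mathrm d\xi)$, and let $S\subset W(\mu;\delta)$ be a set of edges of $\La_r$. Then
\[
\frac{t\delta}2\,\#S\leq\int\big(F(\beta,\xi)-F(\beta-t\one_S,\xi)\big)\,\lambda(\mathrm d\xi).
\]
\end{lem}

\begin{proof}
By \ref{H}, choose $t$ such that $\kappa(\beta-t)\geq\kappa(\beta)-\delta/2$. Write $J^s:=\beta-s\one_S$, and let $0$ stand for the zero pinning on $\pa\La_r$. For $s\leq t$, Lemma \ref{lemginibre} gives $\langle c_e\rangle_{J^s,0}\geq\kappa(\beta-t)$. Hence
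\[
\log\frac{Z(\beta,0)}{Z(J^t,0)}=\int_0^t\sum_{e\in S}\langle c_e\rangle_{J^s,0}\ud s\geq t\Big(\kappa(\beta)-\frac\delta2\Big)\#S .
\]
By Jensen's inequality,
\[
\log\frac{Z(J^t,\xi)}{Z(\beta,\xi)}=\log\mu_{r,\xi}\Big(\exp\Big(-t\sum_{e\in S}c_e\Big)\Big)\geq-t\sum_{e\in S}\mu_{r,\xi}(c_e).
\]
The two left-hand sides add up to $F(\beta,\xi)-F(J^t,\xi)$. Integrate with respect to $\lambda$, and use $\mu(c_e)<\kappa(\beta)-\delta$ for $e\in S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmenergy}]
Take $\rho$ and $\delta$ from Lemma \ref{lemlocal}, and $t$ from Lemma \ref{lemcost}. Pin all of $\La_L$ to a minimizer for $\cE_L(\xi)$. Lemma \ref{lemF} then gives $F(\beta,\xi)\leq\beta\,\cE_L(\xi)$. Since $F\geq0$, Lemma \ref{lemcost} yields
\[
\#W(\mu;\delta)\leq\frac{2\beta}{t\delta}\int\cE_L(\xi)\,\lambda(\mathrm d\xi).
\]
Each edge lies in at most $\#\La_\rho$ of the cubes $x+\La_\rho$, so the theorem follows from Lemma \ref{lemlocal}.
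\end{proof}

Extending $\xi$ by zero shows that
\begin{equation}\label{trivial}
\cE_L(\xi)\leq CL^{d-1}\quad\text{for every }\xi\in\T^{\pa\La_L}.
\end{equation}

\section{Absence of interfaces: Proof of Theorems \ref{thmuniform} and \ref{thminterface}}\label{secproof}

\subsection{Proof of Theorem \ref{thmuniform}}

Take $\rho$ and $\delta$ from Lemma \ref{lemlocal}, and $t$ from Lemma \ref{lemcost}. These numbers depend only on $d,\beta,f$, and $\eta$. Fix $\va\in(0,1/2)$, and take $M$ and $\ell$ from Proposition \ref{propgap}. Below, $K_\va$ denotes constants that depend on $d,\beta$, and $\va$, but not on $L$ or $\mu$. Let $\mu\in\cG_{2L}$, where $L$ is large in terms of $\va$ and $\rho$.

\smallskip
\noindent\textbf{Step 1. Choice of a good surface.}
The cells of Section \ref{seccell} have $2d$ possible orientations. Hence there are continuous local functions $h_1,\dots,h_{2d}$, depending only on $M$ and $\ell$, such that each $\Delta_Q$ has the form $h_j\circ T_{x_Q}$ with $x_Q$ in the base of $Q$. By Proposition \ref{propgap} and lattice symmetry, $\max_\alpha\mu^\alpha(h_j)\leq C\va\ell^{d-1}$. Let
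\[
\Sigma:=\bigcup_{j=1}^{2d}\Bad(\mu;h_j,\va\ell^{d-1}).
\]
By Theorem \ref{thmenergy} and \eqref{trivial}, at most $K_\va L^{d-1}$ sites of $\Sigma$ satisfy $|x|_\infty\leq7L/4$. So there is an integer $r\in[5L/4,7L/4]$ such that
\begin{equation}\label{goodsurface}
\#(\Sigma\cap\pa\La_r)\leq K_\va L^{d-2}.
\end{equation}

\smallskip
\noindent\textbf{Step 2. The total gap.}
Let $\cQ$ be the family of cells that lines $\pa\La_r$. The sites $x_Q$ are distinct points of $\pa\La_r$. If $x_Q\notin\Sigma$, then $\mu(\Delta_Q)\leq C\va\ell^{d-1}$. For the other cells we use \eqref{crude}. By \eqref{cellcount} and \eqref{goodsurface},
\begin{equation}\label{totalgap}
\sum_{Q\in\cQ}\mu(\Delta_Q)\leq C\va L^{d-1}+K_\va L^{d-2}.
\end{equation}

\smallskip
\noindent\textbf{Step 3. Conclusion.}
Let $S$ be the set of edges of $W(\mu;\delta)$ contained in $\La_{L+\rho}$. For large $L$ we have $L+\rho<r-M$, so no edge of $S$ belongs to a cell. The restriction of $\mu$ to $\La_r$ equals $\int\mu_{r,\xi}\,\lambda(\mathrm d\xi)$, where $\lambda$ is the law of $\theta|_{\pa\La_r}$ under $\mu$.

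We apply Lemma \ref{lemcost}, then Proposition \ref{propbracket} with $J=\beta-t\one_S$, and then \eqref{totalgap}. Since $1/M\leq\va$ and $M/\ell\leq\va$, we obtain
\[
\frac{t\delta}2\,\#S\leq C\va L^{d-1}+K_\va L^{d-2}.
\]
By Lemma \ref{lemlocal}, $\#(\Bad(\mu;f,\eta)\cap\La_L)\leq\#\La_\rho\cdot\#S$. Therefore
\[
\limsup_{L\to\infty}\ \sup_{\mu\in\cG_{2L}}\ \frac{\#\big(\Bad(\mu;f,\eta)\cap\La_L\big)}{L^{d-1}}\leq\frac{C\,\#\La_\rho}{t\delta}\,\va .
\]
The numbers $C,\rho,t$, and $\delta$ do not depend on $\va$. Letting $\va\to0$ proves the theorem.
\qed

\subsection{Proof of Theorem \ref{thminterface}}

For part (1), note that $\Bad(\mu;f,\eta)$ is invariant under a subgroup of $\Z^d$ of rank $d-1$. If it were non-empty, it would contain at least $cL^{d-1}$ sites of $\La_L$ for some $c>0$ and all large $L$. Theorem \ref{thmuniform} excludes this. Hence
\[
\mu(f)\leq\max_{\alpha\in\T}\mu^\alpha(f)
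\]
for every continuous local $f$, and by density for every continuous $f$. The set $\cM$ is convex and weakly compact, so the Hahn--Banach theorem gives $\mu\in\cM$.

For part (2), suppose that $s_+\neq s_-$. After replacing $f$ by $-f$ if necessary, we may write $s_+-s_-=3s$ with $s>0$. Choose $R$ such that $|\mu(f\circ T_x)-s_\pm|\leq s$ whenever $\pm x\cdot n\geq R$. Choose a signed coordinate vector $v$ with $v\cdot n\geq d^{-1/2}$, and put $h:=f\circ T_v-f$. By translation invariance, $\mu^\alpha(h)=0$ for all $\alpha$.

Every lattice line parallel to $v$ passes from $\{x\cdot n\leq-R\}$ to $\{x\cdot n\geq R\}$ in at most $N:=\lceil2R\sqrt d\,\rceil+2$ steps. Along these steps, $\mu(f\circ T_x)$ increases by at least $s$. So the line contains a site $x$ with
\[
|x\cdot n|\leq R+1,\qquad\mu(h\circ T_x)\geq s/N .
\]
If the line meets $\La_{\lfloor L/(2d)\rfloor}$ and $L$ is large, this site lies in $\La_L$. Hence $\Bad(\mu;h,s/(2N))$ contains at least $cL^{d-1}$ sites of $\La_L$ for some $c>0$, which contradicts Theorem \ref{thmuniform}.
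\qed

\end{document}
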